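\documentclass[11pt, a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
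\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On higher regulators of Picard modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct classes in the motivic cohomology of compactified Picard modular varieties of every even dimension $2k$. Their Beilinson regulators are non-zero and compute the derivative at the near-central point of the standard $L$-functions of cuspidal representations of $\U(2k,1)$, under two local conditions. The classes are restrictions of new motivic Eisenstein classes on $\U(2k+1,1)$, whose existence is a Manin--Drinfeld theorem for boundary cycles of middle dimension. The result applies to even symmetric powers of elliptic curves, and to conjugate self-dual cuspidal representations of $\GL_n$ of arbitrary rank and regular weight.
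\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
According to Beilinson \cite{Bei}, each trivial zero of a motivic $L$-function should be accounted for by a class in motivic cohomology, and the regulators of these classes should give the leading Taylor coefficient. The model case is Kronecker's limit formula. It expresses $L'(0,\chi)$, for a finite order character $\chi$ of an imaginary quadratic field $E$, through the values of a modular unit at CM points. In terms of groups, this is a restriction from $\U(1,1)$ to $\U(0,1)$.

For Picard modular surfaces, regulator formulas were obtained by Pollack and Shah \cite{PS} with constant coefficients, and by Shi \cite{Shi} for the classes of \cite{LSZ} with non-trivial coefficients. All these classes are pushed forward from modular curves. On a variety of dimension $d$ such a class has degree $2d-1$, while the middle cohomology requires degree $d+1$. So this construction stops at $d=2$.

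We extend Kronecker's construction instead, to the pair $\U(2k,1)\subset\U(2k+1,1)$ for every $k\geq1$. The main difficulty is to find a substitute for modular units. Eisenstein series give classes in Betti and Deligne cohomology, but lifting them to motivic cohomology requires rational equivalences between cycles of codimension $k+1$. We prove that these equivalences exist. To our knowledge, this gives the first higher Chow cycles related to $L$-values of cusp forms on $\U(d,1)$ with $d>2$.

\subsection{Statement of the main results}
Let $W\subset V\subset V'$ be hermitian spaces over $E$ of signatures $(2k,0)$, $(2k,1)$ and $(2k+1,1)$, as in Section \ref{SS:groups}. Let $H\subset G\subset G'$ be their unitary groups. The last two give Shimura varieties $\iota\colon S\to Y$ over $E$, of dimensions $2k$ and $2k+1$, with smooth toroidal compactifications $\ol S$ and $\ol Y$. Our construction follows the diagram
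\[
\CH^k(\ol Y\setminus Y)_{\Qb}\xleftarrow{\ \partial\ }\rH^{2k+1}_M(Y,\Qb(k+1))\xrightarrow{\ \iota^*\ }\rH^{2k+1}_M(S,\Qb(k+1))\longleftarrow\rH^{2k+1}_M(\ol S,\Qb(k+1)).
\]

\subsubsection{Geometric results}
Over $\CC$, the boundary of $\ol Y$ is a disjoint union of abelian varieties of dimension $2k$. The Fourier coefficients of certain theta series of genus $k+1$ are primitive cycles $\beta(T,\phi)$ of codimension $k$ on this boundary (see \eqref{eq:beta}). Let $\cB^\theta$ be their span over all levels. It is a representation of $G'(\AAA_f)$.

\begin{theorem}[Theorem \ref{Thm:boundary}, Theorem \ref{Thm:Eis}]\label{Thm:introA}
\leavevmode
\begin{enumerate}
\item In $\CH^{k+1}(\ol Y_\CC)_\CC$, each $\beta(T,\phi)$ is the product of the Hodge class with a linear combination of special cycles of codimension $k$.
\item Let $f\in\cB^\theta$. Suppose that, for some prime $p$ split in $E$, the $G'(\QQ_p)$-module generated by $f$ is a sum of irreducible generic representations. Then $f=\partial\cE$ for a class $\cE\in\rH^{2k+1}_M(Y,\Qb(k+1))$.
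\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The analogue of (2) for $k=0$ is the Manin--Drinfeld theorem, and $\cE$ is then a modular unit. For zero-cycles on the boundary, a higher-dimensional version was proved by Ma \cite{Ma1} by reduction to modular curves.
\item Our rational equivalences come in the end from Borcherds products on special cycles. Ma \cite{Ma2}, following Ramakrishnan, Garcia and Sreekantan, organizes such elements into a complex in the orthogonal case, and proposes them as a way towards Beilinson's conjectures.
\item In \'etale cohomology, Eisenstein classes can be restricted without a motivic lift. This is the method of Sharifi and of Sangiovanni Vincentelli--Skinner (see \cite{Sha}).
\end{itemize}
\end{remark}

\subsubsection{Results on special values of $L$-functions}
Let $\pi$ be a cuspidal automorphic representation of $G(\AAA)$ with generic base change $\Pi$ to $\GL_{2k+1}(\AAA_E)$. Assume that $\pi_\infty$ is the discrete series contributing to $\rH^{k,k}(S,\CC)$. We impose two local conditions.
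\begin{itemize}
\item[(C1)] For some prime $p$ split in $E$, the factor $L_p(s,\Pi)$ has no pole at $s=0$.
\item[(C2)] For each non-split prime $v$, either $\pi_v$ is generic or $L_v(s,\Pi)$ has no pole at $s=0$.
\end{itemize}
Then $L(s,\Pi)$ has a simple zero at the near-central point $s=0$. We regard $\pi_f$ as a space of harmonic $(k,k)$-forms and fix a model $\pi_{f,\Qb}$. The regulator of a motivic class $\xi$ is a linear form on $\pi_f$. We write $\|\reg(\xi)\|_\pi$ for its norm in the Hodge metric.

\begin{theorem}[Theorem \ref{Thm:main}]\label{Thm:introB}
There are a class $\xi\in\rH^{2k+1}_M(\ol S,\Qb(k+1))$, at a suitable level, and an automorphic representation $\sigma$ of $H(\AAA)$ with cuspidal base change $\Sigma$, such that
\begin{equation}\label{eq:main1}
\langle\reg(\xi),\pi_{f,\Qb}\rangle=(2\pi i)^{4k}\,\frac{\cP(\pi,\sigma)}{L(\frac32,\Sigma)}\,L'(0,\Pi)\cdot\Qb\neq0.
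\end{equation}
Here $\cP(\pi,\sigma)$ is a finite sum of values of a cusp form at CM points (see Definition \ref{def:period}). Moreover, up to a factor in $\Qb^\times$,
\begin{equation}\label{eq:main2}
\|\reg(\xi)\|_\pi^2\sim(2\pi i)^{2k^2+9k+1}\,\frac{L(\frac12,\Pi\times\Sigma)}{L(\frac32,\Sigma)^2\,L(1,\pi,\Ad)\,L(1,\sigma,\Ad)}\;L'(0,\Pi)^2 .
\end{equation}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The theorem applies to $\Sym^{2k}C_E\otimes\chi$ for every $k\geq1$, every non-CM elliptic curve $C/\QQ$ and every non-trivial ring class character $\chi$. It applies with $\chi=1$ if $j(C)$ is non-integral at a split prime (Corollary \ref{Cor:stable}). The class lives on $\ol S$; we do not transfer it to a power of $C$.
\item Since $\Pi$ need not be cuspidal, the theorem also reaches representations of $\GL_n$ of any rank and regular weight (Corollary \ref{Cor:general}).
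\item For $k=1$ a formula like \eqref{eq:main1}, with a Whittaker period, is the main result of \cite{PS}. Condition (C1) replaces their non-distinction hypothesis, and we borrow their use of the Steinberg representation at $p$.
\item Formula \eqref{eq:main2} contains no automorphic period, and every $L$-value in it except $L'(0,\Pi)$ is critical. Beilinson's conjecture also asks for a comparison with the determinant of the Betti--de Rham periods. By \eqref{eq:main2} this becomes a question about critical values, of the kind studied in \cite{Har}. We do not settle that question, and we do not prove that $\xi$ is integral.
\item Theorem \ref{Thm:introB} uses the endoscopic classification (Fact \ref{Fact:class}), whose published proof assumes the twisted weighted fundamental lemma. Theorem \ref{Thm:introA} is independent of it.
\end{itemize}
\end{remark}

\subsection{An overview of the proof}

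\subsubsection{An outline of the proof of the geometric results}
We apply a linear form on $\CH^{k+1}(\ol Y)$ to the generating series of the closures of special cycles. As in \cite{Zha,Liu}, modularity for divisors controls the Fourier--Jacobi coefficients. Because of the boundary they are only quasi-modular, as Greer and Tayou \cite{GrT} found in cohomology. We prove convergence by adapting Pollack's proof \cite{Pol} of the theorem of Bruinier and Raum \cite{BR} (see \cite{Rau} for holomorphic hermitian series).

The new point is that, in this codimension, the completed series is a form $\mathbf F$ of top holomorphic degree on a hermitian modular variety. It satisfies $d\mathbf F=\kappa\wedge\vartheta$, where $\kappa$ is the K\"ahler form and $\vartheta$ is a closed holomorphic form whose coefficients are the boundary cycles. Stokes' theorem then forces $\vartheta=0$.

\subsubsection{An outline of the proof of the $L$-value results}
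The regulator of $\cE$ is given by an Eisenstein series induced from $\sigma$. Its integral over $S$ against $\pi$ is a Rankin--Selberg integral of a type going back to \cite{GPSR}. We compute the archimedean factor by integration by parts. At the finite places we use sections given by the pullback formula of the doubling method (cf. \cite{Shim}). The Rallis inner product formula shows that these sections lie in $\cB^\theta$.

\subsection{Structure of the paper}
Section \ref{Sec:prelim} describes the boundary and the theta series. Section \ref{Sec:boundary} proves the rational equivalences, and Section \ref{Sec:classes} constructs the motivic classes. Section \ref{Sec:pairing} writes the regulator as an integral, which is evaluated in Section \ref{Sec:integral}. Section \ref{Sec:main} contains the proof of Theorem \ref{Thm:introB} and its applications.

\section{Notations and Conventions}
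\begin{itemize}
\item We fix $k\geq1$ and put $r=k+1$. The field $E\subset\CC$ has discriminant $-D$, ring of integers $\cO$ and quadratic character $\epsilon$. The norm on its finite ideles is $|\cdot|_f$.
\item We regard $\Qb$ as a subfield of $\CC$, and $A\sim B$ means that $A\in\Qb^\times B$.
\item We write $\rH_M^{2k+1}(X,\Qb(r))=\CH^r(X,1)\otimes\Qb$. Betti and Deligne cohomology are taken along $E\subset\CC$.
\item Hermitian forms are linear in the first variable. The Gram matrix of a tuple $x$ is $Q(x)$. For a hermitian space $U$, we write $U_f=U\otimes\AAA_f$, and $U^-$ for $U$ with the opposite form. The unitary group acts on the Schwartz space $\cS(U_f^m)$ by $g\phi(x)=\phi(g^{-1}x)$.
\item Haar measures on finite adelic groups give rational volume to compact open subgroups, and $\widehat\cO$ has volume $1$. At level $K$, the integral $\int_S$ includes the factor $\mathrm{vol}(K)$.
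\item $L$-functions have centre $\frac12$ and no archimedean factor.
\end{itemize}

\section{Preliminaries}\label{Sec:prelim}

\subsection{Algebraic groups and Shimura varieties}\label{SS:groups}
Let $V$ have signature $(2k,1)$. After scaling the form, we may write $V=W\oplus Ee_-$ with $(e_-,e_-)=-1$. Put $V'=V\oplus Ee_+$ with $(e_+,e_+)=1$, and
\[
H=\U(W),\qquad G=\U(V),\qquad G'=\U(V').
\]
Let $\ell_0$ be the isotropic line generated by $-e_--e_+$. Its stabilizer $P\subset G'$ has unipotent radical $N$ and Levi factor $E^\times\times H$.

Let $\DD\subset\DD'$ be the balls of negative lines in $V_\RR$ and $V'_\RR$. For neat levels $K\subset K'$ we have Shimura varieties $S=G(\QQ)\backslash\DD\times G(\AAA_f)/K$ and $Y=G'(\QQ)\backslash\DD'\times G'(\AAA_f)/K'$. They are defined over $E$, together with their toroidal compactifications and the map $\iota\colon\ol S\to\ol Y$ \cite{Pink}. We write $\nu\colon B\hookrightarrow\ol Y$ for the boundary divisor and $\cL$ for the Hodge line bundle.

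\subsection{The boundary and special cycles}\label{SS:boundary}
Let $U$ have signature $(d,1)$ with $d\geq2$. Let $X$ be the quotient of its ball by a neat congruence subgroup $\Gamma$. The boundary components $B_\ell$ of $\ol X$ are indexed by the $\Gamma$-orbits of isotropic lines $\ell=Ee$. Put $W_\ell=\ell^\perp/\ell$. Represent a point of the ball by the vector $z$ with $(z,e)=1$, and set
\[
t=-(z,z),\qquad u=z\bmod\ell_\RR .
\]
Then $u$ runs over an affine space under $W_{\ell,\RR}$, and $B_\ell$ is the quotient of this space by the unipotent group $\Gamma_\ell$. For $w\in W_{\ell,\RR}$ and an orthonormal basis $(\varepsilon_j)$, put
\[
[w]=\frac{i}{\sqrt D}\,d(u,w)\wedge d\ol{(u,w)},\qquad \eta=\sum_j[\varepsilon_j]=-\frac{i}{\sqrt D}\,\partial\bar\partial t .
\]
The centre of $\Gamma_\ell$ is generated by $z\mapsto z+c_\ell\sqrt{-D}\,e$ with $c_\ell\in\QQ_{>0}$. So a local equation $q_\ell$ of $B_\ell$ satisfies
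\begin{equation}\label{eq:normal}
-c_\ell\log|q_\ell|=\frac{\pi t}{\sqrt D}+(\text{smooth}),\qquad\text{and hence}\qquad c_\ell B_\ell|_{B_\ell}=-\eta\ \text{ in }\rH^2(B_\ell).
\end{equation}
The bundle $\cL$ is trivial along $B_\ell$.

Let $x\in U^m$ with $Q(x)>0$, and let $\Gamma_x$ be its stabilizer. The special cycle $\ol Z(x)$ is the push-forward to $\ol X$ of the compactified quotient attached to $(x^\perp,\Gamma_x)$. It depends only on the span of $x$. If $x\perp\ell$, we write $B_{x,\ell}\subset B_\ell$ for its boundary component at $\ell$. Let $R^m(B_\ell)\subset\CH^m(B_\ell)_\CC$ be the span of the $B_{x,\ell}$. For $\phi\in\cS(U_f^m)$ and a lift $\tilde w$ of $w\in W_{\ell,f}^m$, define
\[
\phi_\ell(w)=\int_{\AAA_{E,f}^m}\phi(\tilde w+ae)\,da .
\]

\begin{lemma}\label{Lem:R}\leavevmode
\begin{enumerate}
\item The cycle class map identifies $R^m(B_\ell)$ with the space of constant $(m,m)$-forms. The groups $R^m$ are preserved by Galois conjugation, by Hecke correspondences and by $\iota^*$.
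\item If $\phi$ is $\Gamma_\ell$-invariant and $w\in W_\ell^m$ satisfies $Q(w)>0$, then
\[
\sum_{x\in\Gamma_\ell\backslash(\tilde w+\ell^m)}\phi(x)B_{x,\ell}=\phi_\ell(w)\,[w_1]\cdots[w_m].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the universal cover of $B_\ell$, the left side of (2) is the pull-back under $u\mapsto((u,\tilde w_j))_j$ of a periodic point measure on $\CC^m$ with mean density $\phi_\ell(w)$. Averaging over translations does not change the cohomology class, and gives the right side.

Take a rational point as origin of $B_\ell$. Each $B_{x,\ell}$ is a torsion translate of an abelian subvariety, and torsion translations act trivially on rational Chow groups. So $R^m(B_\ell)$ consists of symmetrically distinguished cycles in the sense of \cite{OS}. Such cycles inject into cohomology and are functorial for homomorphisms. As the forms $[w_1]\cdots[w_m]$ span, $R^m(B_\ell)$ contains all of them. Hecke correspondences and $\iota$ act on the boundary by homomorphisms followed by torsion translations. Finally, Galois conjugation permutes the special cycles, hence also the $B_{x,\ell}$.
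\end{proof}

\subsection{Theta series}\label{SS:theta}
Let $\HH_r$ be the hermitian upper half-space. For $\tau\in\HH_r$ put $y=(\tau-\tau^*)/2i$ and $d\tau=\bigwedge d\tau_{cd}$. For an $r$-tuple $x$ put $q^x=\exp(2\pi i\sum(x_c,x_d)\tau_{cd})$.

If $U$ has even dimension, $\U(r,r)(\AAA_f)$ acts on $\cS(U_f^r)$ by the Weil representation with trivial splitting characters. The map $\phi\mapsto\phi_\ell$ is equivariant. We embed $\SL_2$ in $\U(r,r)$ by the last coordinate. A family of differential forms $\mathbf F(\phi)$ on $\HH_r$ is called \emph{modular} if $\gamma^*\mathbf F(\gamma\phi)=\mathbf F(\phi)$ for all rational $\gamma$. A family of functions is \emph{modular of weight $w$} for $\SL_2$ if $F(\gamma\tau,\gamma\phi)=(c\tau_{rr}+d)^wF(\tau,\phi)$.

Let $W$ be positive definite of dimension $2k$. Let $\mu$ be a linear form on constant $(k,k)$-forms on $W_\RR$ which kills the multiples of $\eta$. Let $\mathsf b$ be the sesquilinear form on $\wedge^kW_\RR$ with $\mathsf b(w_1\wedge\dots\wedge w_k,w_1\wedge\dots\wedge w_k)=\mu([w_1]\cdots[w_k])$. For $w\in W^r$ put $\hat w_c=(-1)^{r-c}\bigwedge_{j\neq c}w_j$. For $\psi\in\cS(W_f^r)$ define
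\[
\Theta_{cd}=\sum_{w\in W^r}\psi(w)\,\mathsf b(\hat w_c,\hat w_d)\,q^w,\qquad
\vartheta(\psi,\mu)=\sum_{c,d}\Theta_{cd}\;\frac{\partial}{\partial\tau_{cd}}\lrcorner\,d\tau .
\]

\begin{lemma}\label{Lem:theta}\leavevmode
\begin{enumerate}
\item The holomorphic $(r^2-1)$-form $\vartheta=\vartheta(\psi,\mu)$ is modular and closed.
\item The forms $\vartheta$ and $\partial\log\det y\wedge\vartheta$ are square integrable on Siegel sets.
\item A finite sum of such forms vanishes if, for all its translates under $\U(r,r)(\AAA_f)$, the Fourier coefficients of $\Theta_{rr}$ with positive definite index vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition on $\mu$ says that $\mathsf b$ is trace-free. So the polynomials $\mathsf b(\hat w_c,\hat w_d)$ are pluriharmonic, and $\Theta$ is a modular form \cite{KV}. Its weight is $(r,\dots,r,k;-k,-r,\dots,-r)$, which is the weight of holomorphic $(r^2-1)$-forms.

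The coefficient of $d\vartheta$ at $w$ is a multiple of $\sum(w_c,w_d)\mathsf b(\hat w_c,\hat w_d)$. Up to a constant, this is the value of $\mu$ on the contraction of $[w_1]\cdots[w_r]$ with $\eta$. In the middle degree every contraction is a multiple of $\eta$, by the Lefschetz decomposition. So $d\vartheta=0$.

(2) On a Siegel set we have $y_{11}\gg\dots\gg y_{rr}\gg1$, and all entries of $y$ other than $y_{11}$ are $O(y_{22})$. The terms with $w_1\neq0$ contribute $O(e^{-cy_{11}})$ for some $c>0$. A term with $w_1=0$ contributes only to $\Theta_{11}$, and only if $w_2\neq0$. Hence $\tr(y^{-1}\Theta y^{-1}\Theta^*)$ and $|\tr(y^{-1}\Theta)|^2$ are $O(y_{11}^{-2}e^{-cy_{22}})$. These are the $L^2$-densities of the two forms with respect to Lebesgue measure, and they are integrable.

(3) Only terms with $w_1,\dots,w_k$ independent occur in $\Theta_{rr}$. Fix all entries of $Q(w)$ except the last diagonal one. The resulting series in $\tau_{rr}$, with its exponents shifted, is a finite sum of theta series of the definite spaces $\langle w_1,\dots,w_k\rangle^\perp$. It has weight $k>0$, and it is constant by hypothesis, so it vanishes. Thus $\Theta_{rr}=0$. Translating by $\GL_r(E)$ gives $\Theta=0$.
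\end{proof}

\subsection{Automorphic representations}
The groups $H$, $G$ and $G'$ have rational rank at most $1$, so the following holds for each of them.

\begin{fact}[{\cite{Mok}, \cite[\S2, \S7]{CZ}, \cite{Car}}]\label{Fact:class}
A discrete automorphic representation has an Arthur parameter, which is determined by almost all its local components. At a split prime, its component is the representation of the general linear group attached to this parameter. For a generic parameter, a member of the global packet occurs exactly when the product of the local characters is trivial on the global component group, and then it occurs once. A cohomological representation with generic parameter is tempered at every place.
\end{fact}

\part{The vanishing on the boundary}

\section{The vanishing of boundary cycles in the Chow group}\label{Sec:boundary}

\subsection{The theorem}
In this section $Y=\Gamma\backslash\DD'$ denotes one complex connected component. For a positive definite hermitian matrix $T$ of size $r$ and $\phi\in\cS(V_f'^{\,r})^\Gamma$, define
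\begin{equation}\label{eq:beta}
\beta(T,\phi)=\sum_{\ell\bmod\Gamma}c_\ell\sum_{w\in W_\ell^r,\ Q(w)=T}\phi_\ell(w)\,\big([w_1]\cdots[w_k]\big)^{\prim}\in R^k(B),
\end{equation}
where the primitive part is taken with respect to $\eta$. Let $\mathrm{SC}\subset\CH^k(\ol Y)_\CC$ be the span of the special cycles of codimension $k$.

\begin{theorem}\label{Thm:boundary}
We have $\nu_*\beta(T,\phi)\in c_1(\cL)\cdot\mathrm{SC}$.
\end{theorem}

\subsection{The proof of the theorem}
Fix a linear form $\lambda$ on $\CH^r(\ol Y)_\CC$ which vanishes on $c_1(\cL)\cdot\mathrm{SC}$ and on $\nu_*(\eta R^{k-1}(B))$. We show in four steps that it vanishes on $\nu_*\beta(T,\phi)$.

\medskip
\noindent\textbf{Step I.} We first treat divisors on one special cycle. Let $x'\in V'^k$ with $Q(x')>0$, and put $U=x'^\perp$. This space has signature $(k+1,1)$, so its boundary spaces $W_{U,\ell}$ have dimension $k$. For $\varphi\in\cS(U_f)^{\Gamma_{x'}}$ and $\tau\in\HH_1$, put
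\begin{align*}
A_{x'}(\tau,\varphi)&=\sum_{x_0\in\Gamma_{x'}\backslash U,\ (x_0,x_0)>0}\varphi(x_0)\,\lambda(\ol Z(x',x_0))\,q^{x_0},\\
\theta_{x'}(\tau,\varphi)&=\sum_{\ell\subset U\bmod\Gamma_{x'}}c_\ell\,\lambda(\nu_*B_{x',\ell})\sum_{w\in W_{U,\ell}}\varphi_\ell(w)\,q^w .
\end{align*}

\begin{lemma}\label{Lem:genus1}
The two series
\[
F^+_{x'}=A_{x'}+\frac1{2\pi ik}\frac{d\theta_{x'}}{d\tau},\qquad F_{x'}=A_{x'}+\frac{\theta_{x'}}{4\pi y}
\]
converge and are modular of weight $k+2$. The first is a cusp form.
\end{lemma}

\begin{proof}
Let $X$ be the ball quotient attached to $(U,\Gamma_{x'})$. Let $Z(m,\varphi)$ be the sum of the special divisors of norm $m$, weighted by $\varphi$. These are the coefficients of a modular series of weight $k+2$ with values in $\Pic(X)_\CC$, whose constant term is a multiple of $c_1(\cL)$ \cite{Bor}, \cite[Theorem 3.5]{Liu}.

By \eqref{eq:normal}, each class in $\Pic(X)_\CC$ has a unique extension to $\ol X$ whose restriction to every boundary component is primitive. This extension is linear and sends $\cL$ to $\cL$. The form $[w]-\frac1k(w,w)\eta$ on $W_{U,\ell}$ is primitive. So, by Lemma \ref{Lem:R}(2), the extension of $Z(m,\varphi)$ is
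\begin{equation}\label{eq:extension}
\ol Z(m,\varphi)+\frac mk\sum_\ell c_\ell B_{x',\ell}\sum_{(w,w)=m}\varphi_\ell(w).
\end{equation}
Pushing forward to $\ol Y$ and applying $\lambda$ gives $F^+_{x'}$. Its constant term vanishes for every $\varphi$, so it is cuspidal. The difference $F_{x'}^+-F_{x'}$ is $\frac1k$ times the Maass--Shimura derivative of the weight $k$ form $\theta_{x'}$, so it is also modular.
\end{proof}

\medskip
\noindent\textbf{Step II.} We next bound the coefficients in genus $r$, following the strategy of \cite{Pol}. Let $\Lambda\subset V'$ be an integral $\Gamma$-stable $\cO$-lattice, and let $\Lambda^\vee$ be its dual for the trace form. Let $M$ be a projective $\cO$-module of rank $r$ with a positive definite hermitian form $T$, of covolume $\Delta(M,T)$. Let $\phi$ be a $\Gamma$-invariant function on $\Hom(M,\Lambda^\vee/\Lambda)$ with $|\phi|\leq1$. Put
\[
A(M,T,\phi)=\sum_x\phi(x)\,\lambda(\ol Z(x)),
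\]
where $x$ runs over the finitely many $\Gamma$-orbits of isometric maps $M\to\Lambda^\vee$.

\begin{proposition}\label{Prop:growth}
There is a constant $C$ such that $|A(M,T,\phi)|\ll\Delta(M,T)^C$.
\end{proposition}

\begin{proof}
Constants may depend on $\Lambda$, $\Gamma$ and $\lambda$. Only forms $T$ with bounded denominators contribute. They satisfy $\Delta\gg1$, and those with $\Delta\leq X$ fall into finitely many isomorphism classes. So the supremum $A^*(X)$ of $|A(M,T,\phi)|$ over $\Delta\leq X$ is finite. Since $k/r<1$, the proposition follows by iteration from
\begin{equation}\label{eq:recursion}
A^*(X)\ll X^C\big(1+A^*(CX^{k/r})\big)\qquad(X\geq1).
\end{equation}

Let $\Delta(M,T)\leq X$. Minkowski's theorem for the dual of $M$ gives $M=M'\oplus\mathfrak a$, where $\mathfrak a$ lies in a fixed finite set of ideals and $M'$ has covolume $\Delta'\ll X^{k/r}$. We keep $T|_{M'}$ fixed and vary the rest of $T$. A map $x$ is a pair $(x',x'(\rho)+x_0)$, with $x'\colon M'\to\Lambda^\vee$ isometric, $\rho\in M'\otimes\QQ$ and $x_0\perp x'$. It induces a form $T_{\rho,m}$ which depends only on $\rho$ and $m=(x_0,x_0)$, and $\Delta(M,T_{\rho,m})\asymp m\Delta'$. Consider the cusp forms
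\[
h_{\rho,\phi}(\tau)=\sum_{x'\bmod\Gamma}F^+_{x'}\big(\tau,\phi(x',x'(\rho)+\cdot\,)\big)=\sum_{m>0}a_{\rho,\phi}(m)\,e^{2\pi im\tau}.
\]
As a function of $\rho$, this is supported on a lattice and periodic under a sublattice of index $O(\Delta'^2)$. The exponents satisfy $m\gg1/\Delta'$, and $O(\Delta'^2)$ of them lie in each unit interval. Moreover
\begin{equation}\label{eq:error}
a_{\rho,\phi}(m)=A(M,T_{\rho,m},\phi)+O\big(\Delta'^{\,C}(1+m)^C\big).
\end{equation}
To see this, apply Lemma \ref{Lem:R}(2) with a reduced basis of a free submodule of bounded index in $M'$. The boundary term becomes a sum of values of a fixed polynomial, over vectors of polynomially bounded length in fixed lattices of the definite spaces $W_\ell$.

Regard $h=(h_{\rho,\phi})$ as one vector-valued form, with $\phi$ running over an orthonormal basis. The Weil representation of $V'$ is the tensor product of those of $x'(M')$ and $x'^\perp$. So, by Lemma \ref{Lem:genus1}, $h$ has weight $w=k+2$ for a \emph{unitary} representation of a conjugate of $\SL_2(\ZZ)$. The conjugating matrix is diagonal and depends only on $\mathfrak a$. Hence $\mathsf N=\sup y^{w/2}\|h(\tau)\|$ is attained in a fixed region $y\geq c>0$.

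Let $a(m)$ be the vector of coefficients. Two such vectors are orthogonal unless a fixed translation acts on them by the same eigenvalue, and only $O(1)$ exponents in a unit interval share an eigenvalue. Parseval's formula at $y=1/j$ therefore gives, for $j\geq1$,
\begin{equation}\label{eq:Hecke}
\sum_{m\leq j}\|a(m)\|^2\ll j^w\mathsf N^2,\qquad
\Big\|\sum_{j<m\leq j+1}a(m)e^{2\pi im\tau}\Big\|\ll j^{w/2}e^{-2\pi jy}\,\mathsf N .
\end{equation}
So there is a constant $J$ such that the terms with $m>J$ contribute at most $\mathsf N/2$ to $y^{w/2}\|h\|$ when $y\geq c$. It follows that
\[
\mathsf N\ll\sum_{m\leq J}m^{-w/2}\|a(m)\|\ll\Delta'^{\,C}\big(1+A^*(C\Delta')\big).
\]
The original form $T$ has $m\ll X$. So \eqref{eq:error} and \eqref{eq:Hecke} give \eqref{eq:recursion}.
\end{proof}

\medskip
\noindent\textbf{Step III.} We now form the completed series in genus $r$. The linear form $\mu_\ell=c_\ell\,\lambda\circ\nu_*$ on $R^k(B_\ell)$ kills the multiples of $\eta$. For $\phi\in\cS(V_f'^{\,r})^\Gamma$ put
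\[
A(\phi)=\sum_{x\in\Gamma\backslash V'^r,\ Q(x)>0}\phi(x)\lambda(\ol Z(x))\,q^x,\qquad
\vartheta(\phi)=\sum_{\ell\bmod\Gamma}\vartheta(\phi_\ell,\mu_\ell).
\]
The first series converges absolutely on $\HH_r$ by Proposition \ref{Prop:growth}.

\begin{proposition}\label{Prop:modular}
The form $\mathbf F(\phi)=A(\phi)\,d\tau+\frac i{2\pi}\,\partial\log\det y\wedge\vartheta(\phi)$ is modular.
\end{proposition}

\begin{proof}
The group $\U(r,r)(\QQ)$ is generated by the Siegel parabolic and $\SL_2(\QQ)$. Both summands are modular for the parabolic, since $\ol Z(x)$ depends only on the span of $x$ and $\partial\log\det y$ is invariant. For $\SL_2(\QQ)$ we write
\[
\mathbf F(\phi)=\Big(A(\phi)+\frac{\Theta_{rr}}{4\pi y_{rr}}\Big)d\tau+\frac i{2\pi}\,\partial\log\frac{\det y}{y_{rr}}\wedge\vartheta(\phi).
\]
The function $\det y/y_{rr}$ is $\SL_2(\RR)$-invariant, so the last term is modular by Lemma \ref{Lem:theta}. Applying Lemma \ref{Lem:R}(2) in the first $k$ variables gives
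\[
A(\phi)+\frac{\Theta_{rr}}{4\pi y_{rr}}=\sum_{x'\in\Gamma\backslash V'^k,\ Q(x')>0}\ \sum_{\rho\in\langle x'\rangle}q^{(x',\rho)}\,F_{x'}\big(\tau_{rr},\phi(x',\rho+\cdot\,)\big).
\]
For fixed $x'$, decompose $\phi(x',\cdot)$ into pure tensors along $V'=\langle x'\rangle\oplus x'^\perp$. The inner sum becomes a sum of products of $F_{x'}$ with Jacobi theta series of weight $k$. By Lemma \ref{Lem:genus1} it is modular of weight $2k+2=2r$, which is the weight required for $d\tau$.
\end{proof}

\medskip
\noindent\textbf{Step IV.} Finally we apply Stokes' theorem. The forms $\mathbf F=\mathbf F(\phi)$ and $\vartheta=\vartheta(\phi)$ descend to a neat arithmetic quotient of $\HH_r$. This quotient is complete for the K\"ahler form $\kappa=-\frac i{2\pi}\partial\bar\partial\log\det y$. As $\vartheta$ is closed and holomorphic,
\[
d(\mathbf F\wedge\ol\vartheta)=\kappa\wedge\vartheta\wedge\ol\vartheta .
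\]
The right side is a non-zero constant times $|\vartheta|^2\,d\mathrm{vol}$.

The quotient is covered by finitely many rational translates of a Siegel set. On a Siegel set every $A(\gamma\phi)$ is $O(e^{-cy_{11}})$, because only positive definite indices occur. So $\mathbf F$ and $\vartheta$ are square integrable, by Lemma \ref{Lem:theta}(2) and Proposition \ref{Prop:modular}. On a complete manifold, an integrable form with integrable differential satisfies Stokes' theorem \cite{Gaf}. Hence $\vartheta=0$.

The coefficient of index $T$ in $\Theta_{rr}$ is $\lambda(\nu_*\beta(T,\phi))$, which therefore vanishes. As $\lambda$ was arbitrary,
\[
\nu_*\beta(T,\phi)=c_1(\cL)\cdot Z+\nu_*(\eta\alpha)\qquad\text{with }Z\in\mathrm{SC},\ \alpha\in R^{k-1}(B).
\]
Restrict this to $B$ in cohomology. Since $\beta(T,\phi)$ is primitive and $\cL|_B$ is trivial, \eqref{eq:normal} gives $\eta^2\alpha=0$. By hard Lefschetz $\alpha=0$. This proves Theorem \ref{Thm:boundary}. \qed

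\section{Construction of the motivic classes}\label{Sec:classes}

\subsection{Boundary cycles as an induced representation}
Let $\Omega$ be the space of constant primitive $(k,k)$-forms on $W_\RR$. It is an irreducible representation of $H(\RR)$. Let $\cA$ be the space of smooth functions $\alpha\colon H(\AAA_f)\to\Omega$ with $\alpha(\gamma h)=\gamma\alpha(h)$ for $\gamma\in H(\QQ)$. Forms with algebraic coefficients give a $\Qb$-structure on $\cA$. For a subrepresentation $\sigma_f\subset\cA$, let $I(\sigma,s)$ be the space of smooth functions $f\colon G'(\AAA_f)\to\sigma_f$ with
\[
f(nahg)=|a|_f^{\,s+k+1/2}\,\sigma(h)f(g)\qquad\text{for }nah\in P(\AAA_f).
\]
Put $I(\sigma)=I(\sigma,\frac12)$, and let $\cB$ be this space for $\sigma_f=\cA$.

The cusps of $Y$ are indexed by $P(\QQ)\backslash G'(\AAA_f)/K'$. To $f\in\cB^{K'}$ we attach the cycle in $R^k(B)$ which equals $c_{\ell_0}f(g)(1)$ at the cusp $g$. This is well defined, because $a\in E^\times$ multiplies $t\beta$ by $|a|_f^r$ for $\beta\in\Omega$. Under a change of level, $c_{\ell_0}$ is multiplied by the ramification index along $B$. So $f\mapsto\nu_*f$ is $G'(\AAA_f)$-equivariant.

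Define $\theta_T\colon\cS(W_f^r)\to\cA$ by
\[
\theta_T(\psi)(h)=\sum_{Q(w)=T}\psi(h^{-1}w)\big([w_1]\cdots[w_k]\big)^{\prim}.
\]
For $\phi\in\cS(V_f'^{\,r})$ and $T>0$, the element $f_{T,\phi}(g)=\theta_T((g\phi)_{\ell_0})$ of $\cB$ is the cycle which equals $\beta(T,g\phi)$ on the connected component of $g$.

\begin{definition}
Let $\cB^\theta$ be the $\Qb$-span of the $f_{T,\phi}$ with $T>0$ and $\phi$ valued in $\Qb$.
\end{definition}

\begin{lemma}\label{Lem:descent}
The cycles in $\cB^\theta$ are defined over $E$.
\end{lemma}

\begin{proof}
Fix $x'\in V'^k$ whose Gram matrix is the upper left block of $T$, and put $m=\det T/\det Q(x')$. The special cycle of index $(T,\phi)$ is a finite sum of push-forwards of special divisors $Z(m,\varphi)$ from Shimura varieties of $\U(x'^\perp)$. These divisors and maps are defined over $E$. By uniqueness, so are the extensions \eqref{eq:extension}, and hence their boundary terms. By Lemma \ref{Lem:R}(2), the primitive part of the sum of these boundary terms is $\frac mkf_{T,\phi}$. Taking primitive parts commutes with Galois conjugation, since it is defined by the normal bundle of $B$.
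\end{proof}

\subsection{Motivic Eisenstein classes}

\begin{lemma}\label{Lem:nongeneric}
Let $p$ be split in $E$. The $G'(\QQ_p)$-module spanned by the special cycles of codimension $k$, over all levels, has no generic subquotient.
\end{lemma}

\begin{proof}
The cycles attached to a fixed $x'$ are indexed by $\U(x'^\perp)(\QQ)\backslash G'(\AAA_f)/K'$. By strong approximation, their span is a quotient of a sum of copies of $C_c^\infty(\SL(U_1)\backslash\GL_n(\QQ_p))$. Here $n=2k+2$, $\QQ_p^n=U_1\oplus U_2$ and $\dim U_1=k+2$. The Whittaker functor is exact. So, by the localization principle \cite[\S6]{BZ}, it suffices to show that for every full flag $F_\bullet$ a generic character of its unipotent group is non-trivial on the intersection with $\SL(U_1)$.

There are $k+2$ indices $j\in[1,n]$ for which $U_1$ contains a vector $a\in F_j\setminus F_{j-1}$. There are $k+2$ indices $j\in[0,n-1]$ for which $U_2^\perp$ contains a linear form $b\in F_j^\perp\setminus F_{j+1}^\perp$. As $2k+4>n+1$, some $j$ has both properties. The transvections $1+c\,a\otimes b$, for $c\in\QQ_p$, lie in $\SL(U_1)$, and the character is non-trivial on them.
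\end{proof}

\begin{theorem}\label{Thm:Eis}
Let $f\in\cB^\theta$ have level $K'$. Suppose that, for some split prime $p$, the $G'(\QQ_p)$-module generated by $f$ is a sum of irreducible generic representations. Then $f=\partial\cE$ for some $\cE\in\rH_M^{2k+1}(Y,\Qb(r))$.
\end{theorem}

\begin{proof}
By Theorem \ref{Thm:boundary} and Lemma \ref{Lem:nongeneric}, $\nu_*f$ vanishes over $\CC$. Rational Chow groups inject under field extensions, so it vanishes over $E$ by Lemma \ref{Lem:descent}. Now use the exact localization sequence
\[
\rH_M^{2k+1}(Y,\Qb(r))\xrightarrow{\ \partial\ }\CH^k(B)_{\Qb}\xrightarrow{\ \nu_*\ }\CH^r(\ol Y)_{\Qb}.\qedhere
\]
\end{proof}

\subsection{Vanishing on the boundary of $S$}

\begin{proposition}\label{Prop:extend}
Let $\cE$ be as in Theorem \ref{Thm:Eis}, and let $\pi$ be a tempered cohomological cuspidal representation of $G(\AAA)$ with $\pi_f^K\neq0$. There is a Hecke operator $\mathbf t$, acting as the identity on $(\pi_f^\vee)^K$, such that $\mathbf t\,\iota^*\cE$ extends to a class in $\rH_M^{2k+1}(\ol S,\Qb(r))$.
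\end{proposition}

\begin{proof}
Let $B_S$ be the boundary of $\ol S$. By Lemma \ref{Lem:R}(1), $\partial\iota^*\cE$ lies in $R^k(B_S)$. As above, we may view its elements as functions on $G(\AAA_f)$ with values in forms $t\beta$. They are invariant under the unipotent radical, and $E^\times$ acts on them by $|\cdot|_f^{k+1}$. For $G$, the square root of the modulus character is $|\cdot|_f^k$. So every system of Hecke eigenvalues in $R^k(B_S)$ is non-tempered at the good primes, and differs from that of $\pi^\vee$. Choose $\mathbf t$ which kills $R^k(B_S)$ and is the identity on $(\pi_f^\vee)^K$. Then $\partial(\mathbf t\,\iota^*\cE)=0$.
\end{proof}

\part{Connection to L-values}

\section{The differential forms and the pairing with the motivic classes}\label{Sec:pairing}

\begin{convention}
From now on $\pi$ is as in Theorem \ref{Thm:introB}, and $p$ is the prime in (C1). An element $\omega\in\pi_f$ is a family of $(k,k)$-forms $\omega(g)$ on $\DD$, indexed by $g\in G(\AAA_f)$. These forms are closed and rapidly decreasing on $S$. They are primitive, because $\pi_\infty$ has cohomology only in degree $2k$. In the coordinates attached to $\ell_0$, the ball $\DD$ is $\{u\in W_\RR:|u|<1\}$, and on it $t=1-|u|^2$. Let $du$ be the Euclidean volume form, and let $\omega(g)_0\in\Omega$ be the value at $u=0$.
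\end{convention}

\subsection{The period}
For $\alpha\in\cA$ and $\omega\in\pi_f$, put
\[
\cP(\alpha,\omega)=\int_{H(\QQ)\backslash H(\AAA_f)}\frac{\alpha(h)\wedge\omega(h)_0}{du}\,dh .
\]

\begin{lemma}\label{Lem:sigma}
There is an irreducible $\sigma_f\subset\cA$, supercuspidal at $p$, such that $\cP$ is non-zero on $\sigma_f\otimes\pi_f$.
\end{lemma}

\begin{proof}
This is a Burger--Sarnak argument, as in \cite{HL}. The representation $\pi_p$ is generic, so its restriction to $H(\QQ_p)=\GL_{2k}(\QQ_p)$ contains the Gelfand--Graev representation \cite{BZ}. Hence there is a non-zero $\omega\in\pi_f$ which generates a cuspidal $H(\QQ_p)$-module. By weak approximation $G(\QQ)G(\AAA_f^p)$ is dense in $G(\AAA)$. So, after a translation by $G(\AAA_f^p)$, we have $\omega(1)_0\neq0$. Then $h\mapsto\omega(h)_0$ is a non-zero element of $\cA$ whose components are all supercuspidal at $p$. Take for $\sigma_f$ the complex conjugate of one of them.
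\end{proof}

We fix such a $\sigma$. By Fact \ref{Fact:class} its base change $\Sigma$ is cuspidal, it is tempered, and it occurs once in $\cA$. In particular $\sigma_f$ is defined over $\Qb$.

\begin{definition}\label{def:period}
An $H(\AAA_f)$-invariant form on $\sigma_f\otimes\pi_f$ is unique up to a scalar \cite{AGRS}. So the values of $\cP$ on $\sigma_{f,\Qb}\otimes\pi_{f,\Qb}$ form a $\Qb$-line. We let $\cP(\pi,\sigma)\in\CC^\times$ be a generator.
\end{definition}

\subsection{The Eisenstein series}
The component of $I(\sigma)$ at $p$ is the standard module $|\cdot|^{1/2}\times\sigma_p\times|\cdot|^{-1/2}$. It is a non-split extension
\[
0\to\sigma_p\times\St_2\to I(\sigma)_p\to J_p\to0,\qquad J_p=\sigma_p\times\mathbf 1_{\GL_2},
\]
of irreducible representations, and the submodule is generic. Let $I(\sigma)^{\St}\subset I(\sigma)$ be the corresponding subspace.

\begin{lemma}\label{Lem:Hom}
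We have $\Hom_{G(\QQ_p)}(J_p\otimes\pi_p,\CC)=0$.
\end{lemma}

\begin{proof}
By \cite{Chan}, this space is non-zero only if the Arthur parameters of $J_p$ and $\pi_p^\vee$ form a relevant pair. The first contains the trivial character tensored with the two-dimensional representation of the Arthur $\SL_2$, and the second is tempered. Relevance then forces the trivial character to be a direct summand of the parameter of $\pi_p^\vee$. This contradicts (C1).
\end{proof}

For a holomorphic section $f_s\in I(\sigma,s)$, define a $(k,k)$-form on $Y$ by
\[
\cG(f_s)(g)=\sum_{\gamma\in P(\QQ)\backslash G'(\QQ)}\gamma^*\big(t^{\,s+1/2}f_s(\gamma g)(1)\big).
\]
This is a cuspidal Eisenstein series on a group of rank one. By \cite[Chapter IV]{MW} it has at most a simple pole at $s=\frac12$. The residue is square integrable, and it depends equivariantly on $f_{1/2}$. So the residue map has semisimple image, and it kills $I(\sigma)^{\St}$. By Lemma \ref{Lem:Hom}, residues pair to zero with $\pi_f$. Therefore
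\[
\cZ(f,\omega)=\Big(\int_S\iota^*\cG(f_s)\wedge\omega\Big)\Big|_{s=1/2}
\]
is finite and depends only on $f=f_{1/2}$. It is a $G(\AAA_f)$-invariant form on $I(\sigma)\otimes\pi_f$.

\subsection{Deligne--Beilinson classes}
Let $X$ be $S$ or $Y$. By \cite[Proposition 2.23]{BCLR}, a class in $\rH_D^{2k+1}(X,\RR(r))$ is represented by a pair $(\varphi,\varphi')$ of slowly increasing forms. Here $\varphi$ is an $\RR(k)$-valued $2k$-form, $\varphi'$ is a closed $(2k+1)$-form in $F^r$, and $d\varphi$ is the $\RR(k)$-part of $\varphi'$. On $S$ we put
\[
\langle(\varphi,\varphi'),\omega\rangle=(2\pi i)^{-k}\int_S\varphi\wedge\omega .
\]
This depends only on the class, since $\omega$ is closed, rapidly decreasing and of type $(k,k)$. For a class on $\ol S$ it is the usual pairing with $\rH^{k,k}(\ol S)$.

A real slowly increasing $(k,k)$-form $\cG$ with $\partial\bar\partial\cG=0$ defines a class $[\cG]=(2\pi i)^k(\cG,2\partial\cG)$. We extend this notation, the pairing and the regulator $\reg$ linearly over $\CC$.

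\begin{proposition}\label{Prop:limit}
Let $f\in\cB^\theta\cap I(\sigma)^{\St}$. One can choose $\cE$ in Theorem \ref{Thm:Eis} such that, for all $\omega\in\pi_f$ and a fixed sign,
\[
\langle\reg(\iota^*\cE),\omega\rangle=\pm\frac{\pi}{\sqrt D}\,\cZ(f,\omega).
\]
\end{proposition}

\begin{proof}
Let $f_s$ be the standard section through $f$, and let $\cG$ be the value of $\cG(f_s)$ at $s=\frac12$. It is an automorphic form, hence slowly increasing.

First, for $\beta\in\Omega$ we have $\partial\bar\partial t\wedge\beta=0$, so
\[
\partial\bar\partial(t^a\beta)=-a(a-1)\,\partial\bar\partial\log t\wedge t^a\beta .
\]
The form $\partial\bar\partial\log t$ is $G'(\RR)$-invariant. Taking $a=s+\frac12$ gives $\partial\bar\partial\cG=0$.

Second, we compute the residue of $\partial\cG$ along $B$. The representation $\Omega$ occurs once in the $(k,k)$-forms at a point of $\DD'$. So the constant term of $\cG(f_s)$ is $t^{s+1/2}f_s(g)(1)+t^{1/2-s}\beta_s$ with $\beta_s\in\Omega$. Near a cusp, a closed form is cohomologous to its constant term. Hence $\partial\cG$ is cohomologous there to $\partial t\wedge f(g)(1)$. By \eqref{eq:normal}, the Betti classes of $\reg(\cE)$ and of $\pm\frac{\pi}{\sqrt D}[\cG]$ have the same residue.

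The kernel of the residue on $\rH^{2k+1}(Y)$ is pure of weight $2k+1$, so it contains no non-zero real class in $F^{k+1}$. The two Betti classes therefore agree, and
\[
\reg(\cE)=\pm\tfrac{\pi}{\sqrt D}[\cG]+h\qquad\text{with }h\in\rH^{2k}(Y,\CC).
\]

Finally we show that $h$ does not contribute. The Hecke algebra at the good primes acts on $f$ and $\cG$ by the character attached to $\Sigma\boxplus\mathbf 1_{\GL_2}$. Applying a Hecke projector to $\cE$, we may assume that $h$ lies in this eigenspace. Since $2k<\dim Y$, the group $\rH^{2k}(Y,\CC)$ is $L^2$-cohomology \cite{Zuc}, and it is computed by the discrete spectrum \cite{BC}. By Fact \ref{Fact:class}, $h$ generates a sum of copies of $J_p$. So $\int_S\iota^*h\wedge\omega=0$ by Lemma \ref{Lem:Hom}.
\end{proof}

\section{Computation of the integral}\label{Sec:integral}

\subsection{The archimedean integral}

\begin{lemma}\label{Lem:arch}
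Let $\omega$ be a closed $(k,k)$-form on $\DD$ which is primitive and bounded for the invariant metric. For $\beta\in\Omega$ and large real $a$,
\[
I_a:=\int_\DD t^a\beta\wedge\omega=\frac{\pi^{2k}}{\prod_{j=1}^k(a+j)^2}\cdot\frac{\beta\wedge\omega_0}{du}.
\]
\end{lemma}

\begin{proof}
Put $x=|u|^2=1-t$. Let $\mathsf i$ and $\bar{\mathsf i}$ be the contractions with $\sum u_j\,\partial/\partial u_j$ and its conjugate, and put $\beta'=\mathsf i\bar{\mathsf i}\beta$. Cartan's formula gives
\[
\partial\mathsf i\beta=\bar\partial\bar{\mathsf i}\beta=k\beta,\qquad\partial\beta'=k\,\bar{\mathsf i}\beta .
\]
Write $\{\varrho\}_a=\int_\DD t^a\varrho\wedge\omega$. For large $a$ we can integrate by parts without boundary terms. Doing so with $\partial(t^{a+1}\mathsf i\beta)$ and $\bar\partial(t^{a+1}\bar{\mathsf i}\beta)$ gives
\[
\{\partial x\wedge\mathsf i\beta\}_a=\{\bar\partial x\wedge\bar{\mathsf i}\beta\}_a=\frac k{a+1}I_{a+1}.
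\]
Doing so with $\partial(t^a\bar\partial x\wedge\beta')$ gives
\[
-a\{\partial x\wedge\bar\partial x\wedge\beta'\}_{a-1}+\{\partial\bar\partial x\wedge\beta'\}_a=k\{\bar\partial x\wedge\bar{\mathsf i}\beta\}_a .
\]
As $\omega$ is primitive, $(t\,\partial\bar\partial x+\partial x\wedge\bar\partial x)\wedge\omega=0$. So the left side equals $(a+1)\{\partial\bar\partial x\wedge\beta'\}_a$, and
\[
\{\partial\bar\partial x\wedge\beta'\}_a=\frac{k^2}{(a+1)^2}I_{a+1}.
\]
Applying $\mathsf i\bar{\mathsf i}$ to $\partial\bar\partial x\wedge\beta=0$ gives
\[
x\beta=\partial x\wedge\mathsf i\beta+\bar\partial x\wedge\bar{\mathsf i}\beta+\partial\bar\partial x\wedge\beta' .
\]
Since $\{x\beta\}_a=I_a-I_{a+1}$, we get $I_a=(1+\frac k{a+1})^2I_{a+1}$. So $I_a\prod_{j=1}^k(a+j)^2$ has period $1$ in $a$. As $a\to\infty$, the measure $a^{2k}t^adu$ concentrates at $0$ with mass $\pi^{2k}$. This gives the formula.
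\end{proof}

\subsection{The unfolding}
By Witt's theorem, $G(\QQ)$ has two orbits on the isotropic lines of $V'$. The lines contained in $V$ contribute zero, because the corresponding term is invariant under a unipotent radical of $G$ and $\omega$ is cuspidal. The other orbit is that of $\ell_0$, with stabilizer $H(\QQ)$. For large $s$, Lemma \ref{Lem:arch} therefore gives
\begin{equation}\label{eq:unfold}
\int_S\iota^*\cG(f_s)\wedge\omega=\frac{\pi^{2k}}{\prod_{j=1}^k(s+\frac12+j)^2}\int_{H(\AAA_f)\backslash G(\AAA_f)}\cP(f_s(g),g\omega)\,dg .
\end{equation}

\subsection{The nonarchimedean integrals}
We use the doubling method in the following form.

\begin{fact}[\cite{GPSR,LR,Yam}]\label{Fact:doubling}
Let $U$ have dimension $n$, and let $\varrho$ be a tempered cuspidal representation of $\U(U)$ whose finite part is defined over $\Qb$. Let $\Psi_s$ be a section of the degenerate principal series of $\U(U\oplus U^-)(\AAA_f)$ with character $|\det|_f^{s+n/2}$. Suppose that its values have the form $ca^s$ with $c\in\Qb$ and $a\in\QQ_{>0}$. Then $\varrho(\Psi_s)=\int\Psi_s(g,1)\varrho(g)\,dg$ converges for $\mathrm{Re}(s)>\frac12$, and
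\[
\varrho(\Psi_s)=\frac{L(s+\frac12,\varrho,\mathrm{std})}{\prod_{j=0}^{n-1}L(2s+n-j,\epsilon^j)}\cdot Z^*(s).
\]
The operator $Z^*(s)$ is holomorphic for $\mathrm{Re}(s)>0$, and it is defined over $\Qb$ for rational $s>0$.
\end{fact}

The last assertion holds because each local integral is a rational function of $v^{-s}$ whose Laurent coefficients are finite sums of algebraic numbers.

The space $\VV=V'\oplus W^-$ is the double $V\oplus V^-$, and its diagonal is $\VV^\Delta=\ell_0\oplus W^\Delta$. Let $\mathsf h$ be the Iwasawa height on $\U(\VV)(\AAA_f)$ which extends the character $|\det|_f$ of the stabilizer of $\VV^\Delta$. For $\phi\in\cS(V_f'^{\,r})$ and $\psi\in\cS(W_f^r)$, put
\[
\Phi_s(g)=\mathsf h(g)^{s-1/2}\int_{(\VV_f^\Delta)^r}(\phi\otimes\psi)(g^{-1}x)\,dx .
\]
This is a section with character $|\det|_f^{s+k+1/2}$. For $\alpha\in\sigma_f$ and $g\in G'(\AAA_f)$, define
\begin{equation}\label{eq:section}
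f_s(g)=\int_{H(\AAA_f)}\Phi_s(h^{-1}g,1)\,\sigma(h)\alpha\,dh .
\end{equation}
For fixed $g$ this is a doubling integral for $H$ at $s+\frac12$. So it converges for $\mathrm{Re}(s)>0$, and $f_s\in I(\sigma,s)$.

Put $c_\sigma=L(\frac32,\Sigma)/\prod_{j=3}^{2k+2}L(j,\epsilon^j)$. Let $I^\circ$ be the $\Qb$-span of the sections $c_\sigma^{-1}f_{1/2}$, for $\phi$, $\psi$ and $\alpha$ defined over $\Qb$. By Fact \ref{Fact:doubling} it is a $G'(\AAA_f)$-submodule of $I(\sigma)_{\Qb}$.

\begin{proposition}\label{Prop:value}
We have
\[
\cZ(I^\circ\otimes\pi_{f,\Qb})=(2\pi i)^{2k-2}\,\cP(\pi,\sigma)\,\frac{L(1,\Pi)}{L(\frac32,\Sigma)}\cdot\Qb\neq0.
\]
\end{proposition}

\begin{proof}
Insert \eqref{eq:section} into \eqref{eq:unfold}. The two integrals combine to give $\cP(\alpha,\pi(\Phi_s)\omega)$, which is a doubling integral for $G$. By (C1) the trivial character is not a summand of $\Pi$. So $L(1,\Pi)$ is finite, and it is non-zero by the theorem of Jacquet--Shalika. At $s=\frac12$, the denominator in Fact \ref{Fact:doubling} is $\prod_{j=2}^{2k+2}L(j,\epsilon^j)$. Dividing by $c_\sigma$ leaves $L(1,\Pi)/\big(\zeta(2)L(\frac32,\Sigma)\big)$. Thus the left side is contained in the right side.

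It remains to show that the left side is non-zero. On $G(\AAA_f)$, the functions $\Phi_{1/2}$ span the matrix coefficients of $\cS(V_f^r)$. The local doubling integral is non-zero on these coefficients exactly when $\pi_v$ has a non-zero theta lift to $\U(r,r)(\QQ_v)$ \cite[\S11]{GQT}. Note that $2r=\dim V+1$. At split primes the lift is always non-zero \cite{Min}. At the other primes it is non-zero if the parameter of $\pi_v$ does not contain the trivial character, or if $\pi_v$ is generic \cite[Theorem 4.4]{GI}. This is (C2).

So the operators $\pi(\Phi_{1/2})$ span a non-zero two-sided submodule of $\pi_f\otimes\pi_f^\vee$, which must be the whole space. Lemma \ref{Lem:sigma} now gives the non-vanishing.
\end{proof}

\subsection{Comparison with the boundary cycles}

\begin{proposition}\label{Prop:contain}
We have $I^\circ\subset\cB^\theta$.
\end{proposition}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the perfect pairing on $\cA$ given by the wedge product. The section \eqref{eq:section} satisfies $f_{1/2}(g)=\delta((g\phi)_{\ell_0})$, where $\delta\colon\cS(W_f^r)\to\sigma_f$ is defined by
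\begin{equation}\label{eq:delta}
\langle\delta(\psi_1),\alpha_1\rangle=\int_{H(\AAA_f)}\Big(\int_{W_f^r}h\psi_1\cdot\psi\Big)\,\langle\alpha,h\alpha_1\rangle\,dh .
\end{equation}
We may assume that $\delta\neq0$. We compare this linear form on $\cS(W_f^r)\otimes\cA$ with the global theta map
\[
\psi_1\otimes\alpha_1\longmapsto\Big(\gamma\mapsto\int_{H(\QQ)\backslash H(\AAA_f)}\vartheta\big(\gamma h\psi_1,\ \tfrac{(\,\cdot\,)\wedge\alpha_1(h)}{du}\big)\,dh\Big),\qquad\gamma\in\U(r,r)(\AAA_f).
\]
We claim that \eqref{eq:delta} vanishes on the kernel $\mathcal N$ of this map.

First, \eqref{eq:delta} is supported on the summand $\cS(W_f^r)\otimes\sigma_f^\vee$. There it is the product with a fixed vector for the hermitian form $\int(h\,\cdot,\cdot)\,dh$. This form is positive semi-definite, as in \cite{HLS}. Indeed, this is clear locally if $\sigma_v$ is replaced by the regular representation. The coefficients of a tempered representation are limits of coefficients of the regular one, dominated by a multiple of Harish-Chandra's function \cite{CHH}, and we can pass to the limit. So \eqref{eq:delta} factors through a unitary quotient of the $H(\AAA_f)$-coinvariants. By Howe duality \cite{GT,Min}, this is their unique irreducible quotient $\theta(\sigma_f)$.

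Second, the global theta map is non-zero on this summand. If $\sigma^\vee$ has a non-zero theta lift to some $\U(j,j)$ with $j<r$, then its lift to $\U(r,r)$ is non-zero by the tower property. Otherwise the Rallis inner product formula \cite[Theorem 1.2]{GQT} applies. It expresses the norm of the lift as $L(\frac32,\Sigma)$ times normalized local integrals. The $L$-value is non-zero, by absolute convergence. The finite integrals are non-zero because $\delta\neq0$. The archimedean one is non-zero because $H(\RR)$ is compact and $\Omega$ occurs in $\cS(W_\RR^r)$. Finally, the $\Omega$-isotypic part of the Fock space is irreducible \cite{KV}, so the lift is already non-zero on the pluriharmonic vectors defining $\vartheta$.

Third, the image of the global theta map is unitary by Lemma \ref{Lem:theta}(2), hence semisimple. By Howe duality, each irreducible summand of $\cA$ contributes zero or an irreducible representation, and non-isomorphic summands have non-isomorphic lifts. Since $\sigma_f^\vee$ occurs once, the projection onto $\theta(\sigma_f)$ factors through the global theta map. This proves the claim.

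By Lemma \ref{Lem:theta}(3), $\mathcal N$ is the common kernel of the linear forms $\langle\theta_T(\gamma\psi_1),\alpha_1\rangle$ with $T>0$. So, on any finite-dimensional subspace of $\cS(W_f^r)$, the map $\delta$ is a finite sum $\sum c_j\,\theta_{T_j}\circ\gamma_j$. Let $K'$ fix $\phi$. Take the subspace spanned by the $(g\phi)_{\ell_0}$, with $g$ running over representatives of the finite set $P(\AAA_f)\backslash G'(\AAA_f)/K'$. We obtain $f_{1/2}=\sum c_jf_{T_j,\gamma_j\phi}$. Thus $I^\circ\subset\cB^\theta\otimes\CC$. Both $I^\circ$ and $\cB^\theta$ lie in $\cB_{\Qb}$, so the proposition follows.
\end{proof}

\section{The main results on connection to L-values}\label{Sec:main}

\subsection{Connection to automorphic $L$-functions}
Put $\|\omega\|^2=|\int_S\omega\wedge\ol\omega|$, and let $\|\reg(\xi)\|_\pi$ be the supremum of $|\langle\reg(\xi),\omega\rangle|/\|\omega\|$ over the non-zero $\omega\in\pi_f$.

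\begin{theorem}\label{Thm:main}
Let $\pi$ be a cuspidal automorphic representation of $G(\AAA)$ with generic base change, such that $\pi_\infty$ is the discrete series contributing to $\rH^{k,k}$. Assume \textnormal{(C1)} and \textnormal{(C2)}, and let $\sigma$ be as in Lemma \ref{Lem:sigma}. Then, at a sufficiently small level, there is a class $\xi\in\rH_M^{2k+1}(\ol S,\Qb(k+1))$ satisfying \eqref{eq:main1} and \eqref{eq:main2}.
\end{theorem}

\begin{proof}
First, the quotient $I^\circ/(I^\circ\cap I(\sigma)^{\St})$ is a sum of copies of $J_p$ under $G'(\QQ_p)$. By Lemma \ref{Lem:Hom} and Proposition \ref{Prop:value}, there is $f\in I^\circ\cap I(\sigma)^{\St}$ with $\cZ(f,\cdot)\neq0$. By Proposition \ref{Prop:contain} it lies in $\cB^\theta$. Let $\cE$ be the class of Proposition \ref{Prop:limit}, and let $\xi$ be the extension given by Proposition \ref{Prop:extend}. Then
\[
\langle\reg(\xi),\pi_{f,\Qb}\rangle=(2\pi i)^{2k-1}\,\cP(\pi,\sigma)\,\frac{L(1,\Pi)}{L(\frac32,\Sigma)}\cdot\Qb .
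\]
The archimedean factor of $\Pi$ is $\prod_{|m|\leq k}\Gamma_\CC(s+|m|)$, and its root number is $\pm1$. So the functional equation gives $L(1,\Pi)\sim(2\pi i)^{2k+1}L'(0,\Pi)$. This proves \eqref{eq:main1}.

Second, choose pure tensors $\alpha$ and $\omega$ over $\Qb$ with $\cP(\alpha,\omega)\neq0$. By Schur's lemma, the Hodge metric on $\pi_{f,\Qb}$ is a multiple of a $\Qb$-valued form. Hence
\begin{equation}\label{eq:norm}
\|\reg(\xi)\|_\pi^2\sim(2\pi i)^{8k}\,\frac{L'(0,\Pi)^2}{L(\frac32,\Sigma)^2}\cdot\frac{|\cP(\alpha,\omega)|^2}{\|\omega\|^2}.
\end{equation}

Finally, contracting $\omega\otimes\alpha$ along $\Omega$ gives an $H(\RR)$-invariant vector $\varphi\in\pi\otimes\sigma$. The Ichino--Ikeda formula \cite[Theorem 1.1.6.1]{BPCZ} states, for Tamagawa measures and a large finite set $R$ of places, that
\[
\frac{|\int_{[H]}\varphi|^2}{(\varphi,\varphi)}\sim\prod_{j=1}^{2k+1}L(j,\epsilon^j)\cdot\frac{L(\frac12,\Pi\times\Sigma)}{L(1,\pi,\Ad)L(1,\sigma,\Ad)}\cdot\prod_{v\in R}\int_{H(\QQ_v)}\frac{(h\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)}\,dh .
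\]
Give $H(\RR)$ volume $1$. The Tamagawa number is $2$, so the measure on $H(\AAA_f)$ is then rational, and $\int_{[H]}\varphi\sim\cP(\alpha,\omega)$. The archimedean integral equals $1$, and the finite ones are algebraic \cite[\S4.1]{Har}. The norm of $\alpha$ is algebraic. The volume of $S$ for $t^{-2k-1}du$ is a rational multiple of $(2\pi i)^{2k}$, since $\int c_1(\cL)^{2k}$ is rational. So $\|\omega\|^2\sim(2\pi i)^{2k}(\varphi,\varphi)$. The product of the Dirichlet $L$-values is $\sim(2\pi i)^{(2k+1)(k+1)}$. Therefore
\[
\frac{|\cP(\alpha,\omega)|^2}{\|\omega\|^2}\sim(2\pi i)^{2k^2+k+1}\,\frac{L(\frac12,\Pi\times\Sigma)}{L(1,\pi,\Ad)L(1,\sigma,\Ad)},
\]
and \eqref{eq:main2} follows from \eqref{eq:norm}.
\end{proof}

\subsection{Applications to general linear groups}
We say that a representation of $\GL_n(\AAA_E)$ has \emph{exponents} $m_1,\dots,m_n$ if its archimedean parameter is $\bigoplus_j(z/\bar z)^{m_j}$.

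\begin{corollary}\label{Cor:stable}
Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_{2k+1}(\AAA_E)$ with exponents $-k,\dots,k$ which satisfies \textnormal{(C1)}. For every $V$, it is the base change of a representation $\pi$ to which Theorem \ref{Thm:main} applies.

This includes $\Pi=\Sym^{2k}C_E\otimes\chi$, for a non-CM elliptic curve $C/\QQ$ and a ring class character $\chi$, provided that $\chi\neq1$ or that $j(C)$ is non-integral at a split prime.
\end{corollary}

\begin{proof}
Since $\dim V$ is odd, $G$ is quasi-split at all primes. So we can take $\pi_v$ generic at all primes. As $\Pi$ is cuspidal, $\pi$ is automorphic by Fact \ref{Fact:class}. It is cuspidal because $\pi_\infty$ is tempered.

The symmetric powers are cuspidal by \cite{NT}. If $\chi\neq1$, choose a good ordinary split prime $p=\mathfrak p\bar{\mathfrak p}$ with $\chi(\mathfrak p)\neq1$. The Satake parameters at $\mathfrak p$ are $\chi(\mathfrak p)\varpi^j$ with $|j|\leq k$, where $\varpi$ is not a root of unity. None of them equals $1$, so (C1) holds. If $\chi=1$ and $j(C)$ is non-integral at $p$, then $\Pi_{\mathfrak p}$ is the Steinberg representation, whose $L$-factor is $(1-p^{-s-k})^{-1}$.
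\end{proof}

If the exponents are distinct integers, the $L$-function has a trivial zero at $s=0$ exactly when one of them is $0$. The next corollary treats this case in any rank and weight.

\begin{corollary}\label{Cor:general}
Let $\Pi_0$ be a conjugate self-dual cuspidal representation of $\GL_n(\AAA_E)$, $n\geq2$, whose exponents are distinct integers including $0$. Assume that $\Pi_0$ satisfies \textnormal{(C1)} and is square integrable at a non-split prime $v_0$. For every $k\geq\max|m_j|$, there are $V$ and $\pi$ to which Theorem \ref{Thm:main} applies, with the following properties.
\begin{enumerate}
\item We have $\Pi=\Pi_0\boxplus\chi_1\boxplus\dots\boxplus\chi_{2k+1-n}$ for Hecke characters $\chi_j$, and $L'(0,\Pi)=L'(0,\Pi_0)\prod_jL(0,\chi_j)$. The values $L(0,\chi_j)$ are critical and non-zero.
\item The $\pi_f$-part of the cuspidal cohomology of $S$ has rank $n$, with one Hodge component for each exponent of $\Pi_0$.
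\end{enumerate}
\end{corollary}

\begin{proof}
Choose characters $\chi_j$ of $\AAA_E^\times/E^\times\AAA^\times$ whose exponents are the remaining integers in $[-k,k]$. We may take them ramified at $p$, and non-trivial and pairwise distinct at $v_0$. Then $\Pi$ satisfies (C1), and its factor at $v_0$ has no pole at $0$. Since the exponents of the $\chi_j$ are non-zero, (1) holds.

At infinity take the discrete series of $\U(2k,1)$ of type $(k,k)$. At each prime $v\neq v_0$ take the generic member of the Vogan packet. The component group at $v_0$ equals the global one, so we can choose the member at $v_0$ to make the product of the local characters trivial. The local hermitian spaces then come from a global space $V$, and $\pi$ is automorphic by Fact \ref{Fact:class}. It satisfies (C2).

The $2k+1$ discrete series in the archimedean packet of $\U(2k,1)$ are indexed by the exponents of $\Pi$, and each contributes one Hodge component. The characters of those with indices $0$ and $m$ differ exactly at these two indices. So they agree on the global component group if and only if $m$ is an exponent of $\Pi_0$. This proves (2).
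\end{proof}

\end{document}
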